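\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Setup}[Theorem]{Setup}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\T}{\{t\}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
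\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\Part}[2]{\par\medskip\noindent{\sc Part #1. #2.}\par\nopagebreak\noindent}

\numberwithin{equation}{Theorem}

\begin{document}

\title{Rational points over the open arithmetic disc\\ and modular functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be the quotient field of the ring of power series with integer coefficients and radius of convergence at least one. This field serves in Galois theory as an approximation to $\Q(t)$. We determine the $E$-rational points of all curves of genus at least two over $\Q$: every non-constant point is the $q$-expansion of a morphism from a modular curve $X_1(N)$, and there are only finitely many points up to the substitutions $t\mapsto t^n$. Thus two such power series that satisfy an algebraic equation of genus at least two are congruence modular functions. The result holds over every number field, has an analogue for subvarieties of abelian varieties, and contains the unbounded denominators theorem of Calegari, Dimitrov and Tang.
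\end{abstract}

\section{Introduction}

It is not known whether all finite groups are Galois groups over $\Q$ or, what would suffice, over $\Q(t)$. Harbater \cite{Ha} approached this problem from above. He enlarged $\Z[t]$ to rings of integral power series that converge on a complex disc, and realized all finite groups over their quotient fields. A disc of radius greater than $1$ admits nothing but polynomials, so the limiting case of his construction is the ring $\Z\T$ attached to the open unit disc, with quotient field $E$. Poineau \cite{Poi} carried Harbater's theorem over to the fields $E_K=\Quot(\calO_K\T)$, where $K$ is a number field, and Fehm and Paran \cite{FP14} solved the finite split embedding problems over $E_K$ that are unramified at $t$.

A Galois extension of $E$ is described by finitely many elements subject to finitely many equations, that is, by an $E$-rational point of a variety over $\Q$. What such theorems say about $\Q(t)$ therefore depends on a Diophantine question: which varieties gain points when $\Q(t)$ is enlarged to $E$? The fields that belong to discs of radius less than $1$ are ample \cite{FP11}, so over them a smooth curve with one rational point has infinitely many. Over $\Q(t)$, a curve of genus at least two defined over $\Q$ has only its finitely many constant points. Fehm and Paran point out in \cite{FP14} that it is unclear on which side $E$ falls, and leave open whether it is ample.

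One source of new points is classical. Put $t=e^{2\pi i\tau}$. Cusp forms for $\Gamma_1(N)$ have a basis with integer Fourier coefficients, so the function field of $X_1(N)$ embeds into $E$. Hence every $K$-morphism from $X_1(N)$ to a $K$-variety $V$ defines a point of $V(E_K)$. We call these points, which include the constant ones, {\em modular}. We prove that on a curve of genus at least two there are no others.

\begin{MainTheorem}
Let $C$ be a smooth projective curve of genus at least two over a number field $K$.
\begin{enumerate}
\item[(a)] Every point of $C(E_K)$ is modular.
\item[(b)] There are finitely many points $\phi_1,\dots,\phi_m\in C(E_K)$ such that every point of $C(E_K)$ has the form $\phi_i(t^n)$ with $n\geq1$.
\end{enumerate}
\end{MainTheorem}

In elementary terms, if non-constant $x,y\in\Z[[t]]$ converge for $|t|<1$ and satisfy an irreducible equation $P(x,y)=0$ of geometric genus at least two, then $x$ and $y$ are modular functions for some $\Gamma_1(N)$. No functional equation and no growth condition is assumed.

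The closest earlier result is the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}, which settled a conjecture going back to Atkin and Swinnerton-Dyer \cite{ASD}. It amounts to the case of (a) in which the coordinates of the point are known in advance to be modular functions for a subgroup of finite index in ${\rm SL}_2(\Z)$. We use neither that theorem nor its method, and so obtain a new proof of it (Remark \ref{ubd}), at the price of invoking Serre's modularity conjecture.

The Main Theorem is deduced from results on abelian varieties. These always have uncountably many $E$-rational points, and what matters is the size of the coefficients $b_n$ of the logarithm of a point. Every abelian variety over $\Q$ has non-constant points with $\sum_{n\leq X}|b_n|^2=O(X)$. We show that on a simple abelian variety any saving in the exponent forces the variety to be a factor of some $J_1(N)$ (Theorem \ref{gl2}), and that the points with $\sum_{n\leq X}|b_n|^2=O(\log X)$ are exactly the modular ones (Theorem \ref{growth}). As a further consequence, (a) holds for every subvariety of an abelian variety that contains no translate of a non-zero abelian subvariety (Theorem \ref{sub}).

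The proof runs as follows. For a point on $C$, the Schwarz lemma bounds the $b_n$. The Cartier operator gives congruences between them, and the bounds turn most of these congruences into equalities. This produces matrices that behave like Hecke operators on an initial segment of the series. A transcendence argument (Section \ref{sec:crit}) shows that many of them are endomorphisms of the Jacobian, whose simple factors are therefore of ${\rm GL}_2$-type (Section \ref{sec:hecke}). By the theorems of Ribet and Khare--Wintenberger we can then expand the point as an infinite integral combination of modular points (Section \ref{sec:exp}), and an inequality for Dirichlet convolutions shows that the expansion terminates (Section \ref{sec:dir}). The idea of playing congruences against coefficient bounds, in combination with Serre's conjecture, is due to Li and Long \cite{LL}, who applied it to one-dimensional spaces of noncongruence cusp forms.

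\section{Points and their logarithms}

This section fixes the notation and establishes the integrality properties of points on abelian varieties. Throughout, $K$ is a number field, $\D$ is the open unit disc, $p$ and $\ell$ are primes, and curves are smooth, projective and geometrically connected.

\subsection{Modular points}

\begin{Notation}
Let $\calO_K\T$ be the ring of series in $\calO_K[[t]]$ that converge on $\D$ under every embedding $\sigma\colon K\to\C$, and let $E_K\subseteq K((t))$ be its quotient field. With $E=E_\Q$ we have $E_K=E\otimes K$, see \cite[Proposition 6.3]{FP14}.

We use the model of $X_1(N)$ over $\Q$ whose function field consists of the modular functions for $\Gamma_1(N)$ with rational expansion in $t=e^{2\pi i\tau}$, see \cite[\S3.1]{BGGP}. Put
$$
 M_K=\bigcup_{N\geq1}K(X_1(N))\subseteq K((t)),\qquad M=M_\Q .
$$
By \cite[Theorem 3.52]{Sh}, each element of $M$ is a quotient of cusp forms with integer coefficients. Hence $M_K=M\otimes K\subseteq E_K$. Both fields are stable under $t\mapsto t^n$.

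Let $V$ be a projective $K$-variety. A point $\phi\in V(E_K)$ has a value $\phi(0)\in V(K)$, and for each $\sigma$ it defines a holomorphic map $\D\to V^\sigma(\C)$. It is {\bf modular} if it lies in $V(M_K)$.
\end{Notation}

\begin{Definition}
Let $A$ be an abelian variety over $K$, and let $A(E_K)_0$ be the group of points $\phi\in A(E_K)$ with $\phi(0)=0$. The logarithm of the formal group of $A$ assigns to such a point a series
$$
 \log\phi=\sum_{n\geq1}b_nt^n,\qquad b_n=b_n(\phi)\in\Lie A.
$$
We always write $a_n=nb_n$, so that $\phi^*\omega=\sum_n\langle\omega,a_n\rangle t^{n}\,dt/t$ for every invariant differential $\omega$. The map $\log$ is additive and injective, and it commutes with homomorphisms and with $t\mapsto t^n$. Fix a norm on $\Lie A\otimes_\Q\R$. We say that $\phi$ has {\bf logarithmic growth}, with constant $B$, if
$$
 \sum_{n\leq X}|b_n|^2\leq B\log 2X\qquad\text{for all }X\geq1 .
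$$
\end{Definition}

\subsection{Congruences}

Let $A$ be an abelian variety over $\Q$, let $\calA$ be its N\'eron model over $\Z$, and let $\Lambda=\Lie\calA$. The $p$-th power of an invariant derivation of $\calA_{\F_p}$ is again an invariant derivation. As $\calA$ is commutative, this defines an $\F_p$-linear map
$$
 H_p\colon\Lambda/p\Lambda\to\Lambda/p\Lambda,
$$
which commutes with the endomorphisms of $A$.

\begin{Lemma}\label{neron}
Every $\phi\in A(E)$ extends to a point of $\calA(\Z[[t]])$.
\end{Lemma}

\begin{proof}
The ring $R=\Z[[t]]$ is regular of dimension $2$, and each of its maximal ideals contains a prime number. So $R\otimes\Q$ is a Dedekind domain, and $\phi\in A(R\otimes\Q)$ because $A$ is proper. The map $\Z\to R$ is flat, and its fibres are regular algebras over perfect fields. By Popescu's theorem \cite{Pop}, $R$ is therefore a filtered colimit of smooth $\Z$-algebras $R_i$. The point $\phi$ comes from some $A(R_i\otimes\Q)$, which equals $\calA(R_i)$ by the N\'eron mapping property.
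\end{proof}

\begin{Lemma}\label{cartier}
Let $\phi\in A(E)_0$.
\begin{enumerate}
\item[(a)] For all $n$ and $p$ we have $a_n\in\Lambda$ and $a_{pn}\equiv H_pa_n \bmod p\Lambda$.
\item[(b)] If the image of $\phi$ in $\calA(\F_p[[t]])$ is zero, then $b_n\in p\Lambda\otimes\Z_{(p)}$ for all $n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{neron}, an invariant differential $\omega$ on $\calA$ pulls back to an element of $\Z[[t]]\,dt$, so $a_n\in\Lambda$. Now reduce modulo $p$. The form $\omega$ is closed, and the Cartier operator $\mathcal C$ satisfies $\langle\mathcal C\omega,\partial\rangle^p=\langle\omega,\partial^p\rangle-\partial^{p-1}\langle\omega,\partial\rangle$ for each derivation $\partial$, see \cite[\S7.1]{Ka}. For invariant $\partial$ the last term vanishes, so $\mathcal C\omega=\omega\circ H_p$. Since $\mathcal C$ commutes with pull-back and sends $\sum c_nt^n\,dt/t$ to $\sum c_{pn}t^n\,dt/t$, we get (a).

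For (b), choose coordinates on the formal group of $\calA$. The partial derivatives of the logarithm have coefficients in $\Lambda$, so its homogeneous part of degree $j$ has coefficients in $j^{-1}\Lambda$. The coordinates of $\phi$ lie in $p\Z[[t]]$, and $p^j/j\in p\Z_{(p)}$.
\end{proof}

\begin{Remark}\label{many}
If $A\neq0$, there are uncountably many $\phi\in A(E)_0$ for which the $b_n$ are bounded. Indeed, construct a point of the formal group of $\calA$ over $\Z[[t]]$ degree by degree. At the $n$-th step $b_n$ can be chosen freely in a coset of $\Lambda$, so there are at least two choices in a fixed ball. Then $\log\phi$ converges on $\D$, so each affine coordinate $x$ of $\phi$ is an element of $\Quot(\Z[[t]])$ that is meromorphic on $\D$. To see that $x\in E$ we may assume that $x\in\Z[[t]]$, by \cite[Corollary 2.9]{FP14}. Take $y\in1+t\R[[t]]$ holomorphic on $\D$ such that $xy$ is holomorphic, and choose recursively $u\in 1+t\R[[t]]$ with coefficients in $[0,1]$ such that $yu\in\Z[[t]]$. Then both $yu$ and $xyu$ lie in $\Z\T$.

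Since $M$ is countable, this shows that the Main Theorem fails in genus one.
\end{Remark}

\section{An algebraicity criterion}\label{sec:crit}

Bost \cite[Theorem 2.3]{Bo}, extending work of D.~and G.~Chudnovsky \cite{CC}, proved that a subspace of $\Lie A$ that is stable under almost all $H_p$ is the Lie algebra of an abelian subvariety. We need a version that involves only finitely many primes, tolerates exceptions among them, and is uniform in the subspace. Criteria with finitely many primes were given by Graftieaux \cite{Gra}, and exceptional primes were allowed by Herblot \cite{He}. We prove the statement we need by the method of these authors.

For a finite set $S$ of primes put $\mu(S)=\sum_{p\in S}(\log p)/p$. By Mertens' theorem, the set of all primes up to $X$ has $\mu=\log X+O(1)$.

\begin{Proposition}\label{crit}
Let $A$ be an abelian variety of dimension $n$ over $\Q$, and let $\kappa=1/(5n(n+1))$. The following holds for all $X$ that are sufficiently large in terms of $A$ and the norm. Let $1\leq d<n$, let $\partial_1,\dots,\partial_d\in\Lambda$ be linearly independent of norm at most $X^\kappa$, and let $S$ be a set of primes with $\mu(S)\leq\kappa\log X$. Suppose that the span of the $\partial_i$ in $\Lambda/p\Lambda$ is stable under $H_p$ for each $p\leq X$ outside $S$. Then the $\partial_i$ lie in the Lie algebra of a proper abelian subvariety of $A$ defined over $\Q$.
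\end{Proposition}

\begin{proof}
Suppose not. The smallest abelian subvariety of $A_\C$ whose Lie algebra contains the $\partial_i$ is invariant under ${\rm Aut}(\C)$, so it is $A_\C$. Implied constants will depend only on $A$ and the norm.

Embed $A$ into $\mathbb P^r_\Q$ so that the origin is $(1:0:\dots:0)$ and the first $n$ of the affine coordinates $x_1,\dots,x_r$ are algebraically independent on $A$. Let $R=\Z[x_1,\dots,x_r]\subseteq\Q(A)$. There is an integer $N\geq1$ such that $\Spec R[1/N]$ is open in $\calA$ and $N\partial(R)\subseteq R$ for all $\partial\in\Lambda$. Multiply the $\partial_i$ by $N$ and add the prime divisors of $N$ to $S$. Now the $\partial_i$ are commuting derivations of $R$ of norm $O(X^\kappa)$, and $\mu(S)\leq\kappa\log X+O(1)$. For $P\in R$, the function $P(\exp\sum z_i\partial_i)$ has the Taylor series $\sum_\alpha\partial^\alpha P(0)z^\alpha/\alpha!$, and all $\partial^\alpha P(0)$ are integers.

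\Part{A}{An auxiliary function}
Put $D=\lfloor X^{1/(n+1)}\rfloor$ and $L=\lceil D^{1+1/n}\rceil$. The $x_j\circ\exp$ are bounded by $1$ near $0$. So by Cauchy's inequality, each monomial $P$ satisfies $|\partial^\alpha P(0)|\leq e^{O(L\log D)}$ for $|\alpha|<L$. There are $O(D^{n-1/n})$ such indices $\alpha$, as $d\leq n-1$, and there are $D^n$ monomials in $x_1,\dots,x_n$ with partial degrees less than $D$. Siegel's lemma gives a non-zero integral combination $P$ of these monomials, with coefficients of size $e^{O(L)}$, such that $\partial^\alpha P(0)=0$ for $|\alpha|<L$.

We use the following case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}. There is a constant $c$, depending only on $A\subseteq\mathbb P^r$, such that if a form of degree $D'$ does not vanish on $A$ but vanishes at $0$ to order greater than $cD'^n$ along a subspace of $\Lie A_\C$, then this subspace is tangent to a proper abelian subvariety. It follows that some $\xi=\partial^\alpha P(0)$ is non-zero, and that the least possible $m=|\alpha|$ satisfies $L\leq m\leq c(nD)^n\leq X$. Fix such a $\xi$.

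\Part{B}{An upper bound}
The embedding is given by theta functions $\vartheta_0,\dots,\vartheta_r$ with $\vartheta_0(0)=1$ and $|\vartheta_j(w)|\leq e^{O(1+|w|^2)}$. Evaluating $\vartheta_0^{nD}\cdot(P\circ\exp)$ at $\sum z_i\partial_i$, we get an entire function of $z$ in which $z^\alpha$ has the coefficient $\xi/\alpha!$. It is bounded by $e^{O(m)}$ on the polydisc of radius $X^{-\kappa}\sqrt{m/D}$. Since $m/D\geq D^{1/n}$, Cauchy's inequality gives
\begin{equation}\label{up}
 \log|\xi|\leq m\log m+\kappa m\log X-\frac{m}{2n}\log D+O(m).
\end{equation}

\Part{C}{A lower bound}
Let $p\leq m$ with $p\notin S$. By hypothesis there are integers $c_{ij}$ such that $\nabla_i=\partial_i^p-\sum_jc_{ij}\partial_j$ maps $R$ into $pR$. Write $\alpha_i=pq_i+r_i$ with $0\leq r_i<p$. The operator $\prod_i\nabla_i^{q_i}\partial_i^{r_i}$ differs from $\partial^\alpha$ by a polynomial of degree less than $m$ in the $\partial_i$. Applying it to $P$ and evaluating at $0$, we thus get $\xi$. Hence $v_p(\xi)\geq\sum q_i\geq m/p-d$. Summing over $p$, with the estimates of Mertens and Chebyshev, we find
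\begin{equation}\label{low}
 \log|\xi|\geq m\log m-\kappa m\log X-O(m).
\end{equation}
Together, (\ref{up}) and (\ref{low}) give $\frac{\log X}{2n(n+1)}\leq2\kappa\log X+O(1)$, which is false for large $X$.
\end{proof}

In the remainder of this section and in the next one, $A$ is a simple abelian variety of dimension $g$ over $\Q$. We regard the division algebra $\Delta=\End_\Q(A)\otimes\Q$ as an algebra of linear maps of $\Lie A$. Linear maps are measured by the operator norm.

\begin{Corollary}\label{endo}
There is $0<\kappa<1$ such that the following holds for all large $X$. Let $T\in\End_\Z(\Lambda)$ have norm at most $X^\kappa$, and suppose that $T$ commutes with $H_p$ for all $p\leq X$ outside a set $S$ with $\mu(S)\leq\kappa\log X$. Then $T\in\Delta$.
\end{Corollary}

\begin{proof}
Apply Proposition \ref{crit} to $A\times A$ and the vectors $(e_i,Te_i)$, where $e_1,\dots,e_g$ is a fixed basis of $\Lambda$. The graph of $T$ is then tangent to a proper abelian subvariety $G$ of $A\times A$. As $A$ is simple, $\dim G=g$. So $\Lie G$ is the graph of $T$, the first projection $G\to A$ is an isogeny, and $T\in\Delta$.
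\end{proof}

The matrices of the next section are too large for this corollary. The following lemma removes the restriction on the exponent, for suitable values of the parameter. Let $\calR_Y$ be the group of all $T\in\End_\Z(\Lambda)$ that commute with $H_p$ for every $p\leq Y$.

\begin{Lemma}\label{gap}
For each $k>0$ there are arbitrarily large $Y$ such that all elements of $\calR_Y$ of norm at most $Y^k$ lie in $\Delta$.
\end{Lemma}

\begin{proof}
Let $r$ be the largest integer with the following property: there is $\beta\geq1$ such that, for all large $Y$, the group $\calR_Y$ contains $r$ linearly independent elements of norm at most $Y^\beta$. The identity shows that $r\geq1$. Fix such a $\beta$. We may assume that $k\geq\beta^2/\kappa$. By the maximality of $r$, there are arbitrarily large $Y$ for which the elements of $\calR_Y$ of norm at most $Y^k$ span a $\Q$-vector space $U$ of dimension exactly $r$.

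Put $X=Y^{k/\beta}\geq Y$. Then $U$ has a basis $T_1,\dots,T_r$ in $\calR_Y$ of norm at most $Y^\beta\leq X^\kappa$. It also has a basis in $\calR_X\subseteq\calR_Y$ of norm at most $X^\beta=Y^k$. Let $Q$ be a non-zero $r\times r$ minor of the coordinate matrix of this second basis. Then $|Q|\leq X^{O(1)}$, and $QT_i\in\calR_X$ by Cramer's rule. Hence $T_i$ commutes with $H_p$ for all $p\leq X$ outside the set $S$ of prime divisors of $Q$. Treating the primes below and above $\log X$ separately, we get $\mu(S)=O(\log\log X)$. By Corollary \ref{endo}, $U\subseteq\Delta$ once $Y$ is large.
\end{proof}

\section{Approximate Hecke operators}\label{sec:hecke}

We now show that a single slowly growing point forces $A$ to have many endomorphisms. Recall that $A$ is of {\bf ${\rm GL}_2$-type} if $\Delta$ contains a number field of degree $g$.

\begin{Theorem}\label{gl2}
Let $A$ be a simple abelian variety over $\Q$. Suppose that there are $0\neq\phi\in A(E)_0$ and $0<\delta<1$ with $\sum_{n\leq X}|b_n|^2=O(X^{1-\delta})$. Then $A$ is of ${\rm GL}_2$-type.
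\end{Theorem}

By Remark \ref{many}, the hypothesis cannot be weakened to $\delta=0$.

\begin{proof}
Implied constants depend on $A$, $\phi$ and $\delta$. We have
\begin{equation}\label{size}
 \sum_{n\leq X}|a_n|^2\ll X^{3-\delta}.
\end{equation}

\Part{A}{The operators $T_\ell$}
By Lemma \ref{cartier}(a), the subgroup of $\Lambda$ generated by the $a_n$ has an $H_p$-stable image in $\Lambda/p\Lambda$ for every $p$. It is non-zero and $A$ is simple, so Proposition \ref{crit} shows that its rank is $g$. Choose $n_1,\dots,n_g$ such that $a_{n_1},\dots,a_{n_g}$ generate a subgroup of finite index $e$ in $\Lambda$. For each prime $\ell$ define a linear map $T_\ell$ of $\Lie A$ by
$$
 T_\ell\,a_{n_i}=e\,a_{\ell n_i}\qquad(i=1,\dots,g).
$$
If $v\in\Lambda$ and $ev=\sum k_ia_{n_i}$, then the $k_i$ are integers and $T_\ell v=\sum k_ia_{\ell n_i}$. Thus $T_\ell\in\End_\Z(\Lambda)$, and by Lemma \ref{cartier}(a)
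\begin{equation}\label{TH}
 T_\ell\equiv eH_\ell \mod \ell .
\end{equation}

\Part{B}{Good primes}
Let $Y\geq\max n_i$ be large. Call $\ell$ {\em good} if $\ell>Y^{24/\delta}$ and
$$
 |a_{\ell n}|\leq\ell^{1-\delta/4}\qquad\text{for all }n\leq Y^2 .
$$
Let $Z\geq Y^{24/\delta}$. A prime $\ell\in(Z,2Z]$ that is not good has a multiple $\ell n\leq2Y^2Z$, with $n\leq Y^2$, such that $|a_{\ell n}|^2>Z^{2-\delta/2}$. Different primes give different multiples, since $n<Z$. By (\ref{size}), the number of these primes is $\ll Y^6Z^{1-\delta/2}\leq Z^{1-\delta/4}$. Summing over dyadic intervals, we obtain
\begin{equation}\label{bad}
 \sum_{\ell\text{ not good}}\frac{\log\ell}{\ell}\leq\frac{24}{\delta}\log Y+O(1).
\end{equation}

\Part{C}{Commutation relations}
Let $\ell$ be good. Then $T_\ell$ has norm $O(\ell^{1-\delta/4})$. For $n\leq Y^2$, the vector $T_\ell a_n-ea_{\ell n}$ lies in $\ell\Lambda$ by (\ref{TH}) and Lemma \ref{cartier}(a). Since $|a_n|\ll Y^3\leq\ell^{\delta/8}$, its norm is $O(\ell^{1-\delta/8})$. For large $Y$ it must vanish:
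$$
 T_\ell\,a_n=e\,a_{\ell n}\qquad\text{for all }n\leq Y^2 .
$$
For $p\leq Y$ we apply this with $n=pn_i$, and find modulo $p$ that
$$
 T_\ell H_pa_{n_i}\equiv T_\ell a_{pn_i}=e\,a_{p\ell n_i}\equiv eH_pa_{\ell n_i}=H_pT_\ell a_{n_i}.
$$
The $a_{n_i}$ generate a group containing $e\Lambda$, so $eT_\ell\in\calR_Y$.

Next let $u$ belong to a fixed $\Z$-basis of $\End_\Q(A)$. By (\ref{TH}), the map $uT_\ell-T_\ell u$ is divisible by $\ell$ in $\End_\Z(\Lambda)$, and its norm is $O(\ell^{1-\delta/4})$. So it is zero, and $T_\ell$ commutes with $\Delta$.

\Part{D}{Conclusion}
Let $F$ be the centre of $\Delta$, and fix an $F$-linear map $T$ of $\Lie A$ with $T\Lambda\subseteq\Lambda$. Take $\kappa$ from Corollary \ref{endo}, put $k=25/(\delta\kappa)$, choose a large $Y$ as in Lemma \ref{gap}, and let $X=Y^k$. If $\ell\leq X$ is good, then $eT_\ell$ is an element of $\calR_Y$ of norm at most $Y^k$. Hence $T_\ell\in\Delta$, and so $T_\ell\in F$ by Part C. Thus $T$ commutes with $T_\ell$, and by (\ref{TH}) with $H_\ell$, as $\ell>e$. By (\ref{bad}), the remaining primes up to $X$ form a set $S$ with $\mu(S)\leq\kappa\log X$. Corollary \ref{endo} gives $T\in\Delta$.

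We have shown that $\End_F(\Lie A)\subseteq\Delta$. Since $\Delta$ has no zero divisors, $\Lie A$ has dimension one over $F$, that is, $[F:\Q]=g$.
\end{proof}

\section{Expansion in modular points}\label{sec:exp}

By Ribet's theorem \cite[Theorem 4.4]{Ri} and Serre's modularity conjecture, proved by Khare and Wintenberger \cite{KW}, every simple abelian variety of ${\rm GL}_2$-type over $\Q$ is isogenous to the quotient $A_f$ of $J_1(N)$ attached to a newform $f$ of weight two. In this section we describe all points of $A_f(E)_0$ in terms of the modular parametrization. We first collect the facts that we use about newforms.

\begin{Setup}\label{newform}
Let $f=\sum\lambda_nt^n$ be a normalized newform of weight $2$, level $N$ and character $\eps$, where $\eps(p)=0$ for $p\mid N$. Let $F=\Q(\lambda_1,\lambda_2,\dots)$ and $A=A_f$. Put $h(n)=\lambda_n/n$, and write $*$ for Dirichlet convolution.

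(i) The ring $\calO=\End_\Q(A)$ is an order of $F$ that contains all $\lambda_n$ and $\eps(p)$, and $\Lie A$ is a line over $F$. The variety $A$ has good reduction outside $N$. The map $X_1(N)\to A$ that sends the cusp $\infty$ to $0$ defines a modular point $\psi\in A(E)_0$ with
$$
 b_n(\psi)=h(n)\,v\qquad\text{for some }0\neq v\in\Lie A .
$$
This is Shimura's construction, see \cite[\S3.1]{BGGP}.

(ii) The function $h$ is multiplicative, and
$$
 \Big(\sum_{j\geq0}h(p^j)z^j\Big)^{-1}=1-\frac{\lambda_p}{p}z+\frac{\eps(p)}{p}z^2=(1-\alpha_pz)(1-\beta_pz)
$$
with $|\alpha_p|,|\beta_p|\leq p^{-1/2}$. By Rankin's theorem \cite{Ra}, $\sum_{n\leq X}|\lambda_n|^2$ is asymptotic to a positive multiple of $X^2$. The conjugates of $f$ are newforms, so all this holds under each embedding of $F$ into $\C$. We denote the convolution inverse of $h$ by $\tilde h$.

(iii) Let $W=\Hom(V_\ell A,\Q_\ell(1))$, let $p\neq\ell$, and let $W_{I_p}$ be the space of coinvariants of inertia at $p$. Over each field factor of $F\otimes\Q_\ell$, the arithmetic Frobenius satisfies
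$$
 \det(1-z\Frob_p\mid W_{I_p})=1-\lambda_pz+\eps(p)pz^2 .
$$
For $p\nmid N$ this comes from the Eichler--Shimura relation. On our model of $X_1(N)$ it reads $\lambda_p=p\pi^{-1}+\eps(p)\pi$, with $\pi$ the Frobenius endomorphism \cite[\S3]{Gro}. Thus $W$ is the Galois representation attached to $f$, and the formula for $p\mid N$ is Carayol's theorem \cite{Ca}.
\end{Setup}

The next result is in the spirit of Honda's description \cite{Ho} of the formal group of an elliptic curve by its $L$-series.

\begin{Proposition}\label{expand}
There is an integer $\nu\geq1$, depending only on $f$, such that for each $\phi\in A(E)_0$ there are $m_1,m_2,\ldots\in\calO$ with
$$
 \nu\log\phi=\sum_{d\geq1}m_d\,\log\psi(t^d),\qquad\text{that is,}\qquad \nu\,b_n(\phi)=(m*h)(n)\,v .
$$
\end{Proposition}

\begin{proof}
Fix $p$ and $\ell\neq p$. Let $G$ be the identity component of $\calA_{\F_p}$, let $\pi$ be its Frobenius endomorphism, and put
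$$
 \theta=p-\lambda_p\pi+\eps(p)\pi^2\in\End(G).
$$
We have $V_\ell G=(V_\ell A)^{I_p}$ by \cite[Lemma 2]{ST}. So $W_{I_p}=\Hom(V_\ell G,\Q_\ell(1))$, and $\Frob_p$ acts on this space as the transpose of $p\pi^{-1}$. By Setup \ref{newform}(iii) and the Cayley--Hamilton theorem, $\theta$ annihilates $V_\ell G$. The connected group $\theta(G)$ thus has trivial Tate module, hence is unipotent, and so it is killed by some power $p^{k_p}$. If $p\nmid N$, then $G$ is an abelian variety and we take $k_p=0$.

Modulo $p$ we have $\pi\circ\phi=\phi(t^p)$. Therefore the point
$$
 p^{k_p}\big(p\,\phi(t)-\lambda_p\,\phi(t^p)+\eps(p)\,\phi(t^{p^2})\big)
$$
reduces to zero. With the convention that $b_x=0$ for $x\notin\Z$, Lemma \ref{cartier}(b) gives
$$
 b_n-\frac{\lambda_p}{p}\,b_{n/p}+\frac{\eps(p)}{p}\,b_{n/p^2}\;\in\;p^{-k_p}\Lambda\otimes\Z_{(p)} .
$$
The left side is the convolution of $b$ with the Euler factor of $\tilde h$ at $p$. The other Euler factors have coefficients in $\calO\otimes\Z_{(p)}$, so $b*\tilde h$ takes its values in the same module. As this holds for all $p$, it takes its values in the lattice $\prod_pp^{-k_p}\cdot\Lambda$. Choose $\nu$ so that it multiplies this lattice into $\calO v$, and define $m_d$ by $m_dv=\nu\,(b*\tilde h)(d)$.
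\end{proof}

\section{Dirichlet convolutions}\label{sec:dir}

We keep Setup \ref{newform}. Each term of the expansion in Proposition \ref{expand} contributes an amount of order $\log X$ to $\sum_{n\leq X}|b_n|^2$. If the terms were orthogonal, logarithmic growth would leave room for only finitely many. The purpose of this section is to control the failure of orthogonality.

For a complex sequence $x$ and $s>0$ put $\|x\|_s^2=\sum_n|x_n|^2n^{-2s}$. Rankin's theorem and partial summation give, under each embedding of $F$,
$$
 \|h\|_s^2\asymp1/s\qquad(0<s\leq1).
$$
The passage to a torus in the following proof is the device used for GCD sums in \cite{ABS}.

\begin{Lemma}\label{orth}
Let $\eta>0$. If $x$ has at most $k$ non-zero terms and $s>0$, then
$$
 \|x\|_s\,\|h\|_s\ll_\eta k^\eta\,\|x*h\|_s .
$$
\end{Lemma}

\begin{proof}
Multiply $x_n$ and $h(n)$ by $n^{-s}$. This preserves the bounds for $\alpha_p$ and $\beta_p$, and turns $\|\cdot\|_s$ into the $\ell^2$-norm. There is a set $S$ of fewer than $k$ primes such that the vectors $(v_p(d))_{p\in S}$ are distinct for $d$ in the support of $x$: as long as two of them agree, adding a suitable prime increases the number of distinct vectors.

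Let $d'$ be the part of $d$ prime to $S$, and let $h'$ be the restriction of $h$ to the integers prime to $S$. In the Hilbert space of square-summable functions on those integers, let $y_d$ be the function that is $x_dh'(n/d')$ on multiples $n$ of $d'$ and zero elsewhere. Then $\|y_d\|=|x_d|\,\|h'\|$. On the torus $\{(z_p)_{p\in S}:|z_p|=1\}$, with its Haar probability measure, define
$$
 P(z)=\sum_dy_d\prod_{p\in S}z_p^{v_p(d)},\qquad w(z)=\prod_{p\in S}|(1-\alpha_pz_p)(1-\beta_pz_p)|^{-2}.
$$
Parseval's identity gives
$$
 I:=\int\|P\|^2=\|x\|^2\|h'\|^2,\qquad\int\|P\|^2w=\|x*h\|^2,\qquad\|h'\|^2\int w=\|h\|^2 ,
$$
and $\|P(z)\|^2\leq kI$ by the Cauchy--Schwarz inequality. For real $a$, Parseval's identity applied to $((1-\alpha_pz)(1-\beta_pz))^{-a}$ shows that
$$
 \int w^a=\prod_{p\in S}\big(1+O_a(1/p)\big)\ll_a(\log3k)^{O_a(1)}.
$$
Take $a=-2/\eta$, so that $\int w^{-2/\eta}\leq ck$ with $c=c(\eta)$, and let $u=(2ck^2)^{-\eta/2}$. The set where $w<u$ has measure at most $u^{2/\eta}ck=1/(2k)$. It therefore carries at most half of the integral $I$, and $\|x*h\|^2\geq uI/2$. Consequently
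$$
 \|x\|^2\|h\|^2=I\int w\leq\frac2u\,\|x*h\|^2\int w\ll_\eta k^{2\eta}\|x*h\|^2 .\qedhere
$$
\end{proof}

\begin{Proposition}\label{finite}
Let $m_1,m_2,\ldots\in\calO$, and suppose that for each $\sigma\colon F\to\C$
$$
 \sum_{n\leq X}|\sigma(m*h)(n)|^2\leq B\log2X\qquad\text{for all }X\geq1.
$$
Then $\sum_d\sum_\sigma|\sigma m_d|^2$ is bounded in terms of $f$ and $B$. In particular, the $m_d$ lie in a finite set and the number of non-zero ones is bounded, both in terms of $f$ and $B$.
\end{Proposition}

\begin{proof}
Implied constants depend only on $f$ and $B$. Put
$$
 Z(D)=2+\sum_{d\leq D}\sum_\sigma|\sigma m_d|^2 .
$$
A non-zero algebraic integer has a conjugate of absolute value at least $1$. Hence $Z(D)$ bounds the number of non-zero $m_d$ with $d\leq D$, and it bounds each of the sums $\sum_{d\leq D}|\sigma m_d|$. Below we treat one embedding at a time and omit it from the notation. Write $b=m*h$.

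\Part{A}{A rough bound}
We have $m=b*\tilde h$, where $\tilde h$ is multiplicative, vanishes outside the cube-free integers, and satisfies $|\tilde h(p)|^2+|\tilde h(p^2)|^2\leq5/p$. Let $\omega(e)$ be the number of prime divisors of $e$, and let $y>0$. By the Cauchy--Schwarz inequality,
$$
 |m_n|^2\leq(1+2y)^{\omega(n)}\sum_{e\mid n}y^{-\omega(e)}|\tilde h(e)|^2|b_{n/e}|^2 .
$$
For $n\leq D$ the first factor is at most $D^{3y}$. Therefore
$$
 \sum_{n\leq D}|m_n|^2\leq D^{3y}\cdot B\log2D\cdot\prod_{p\leq D}\Big(1+\frac{5}{yp}\Big).
$$
With $y=(\log D)^{-1/2}$ we obtain, for $D\geq3$,
\begin{equation}\label{rough}
 \log Z(D)\ll(\log D)^{2/3}.
\end{equation}

\Part{B}{A recursive bound}
Define $s$ by $D^s=Z(D)^2$. By (\ref{rough}) we have $0<s\leq1$ for large $D$. Let $x$ be the sequence that equals $m$ up to $D$ and vanishes afterwards. Then $x*h$ agrees with $b$ up to $D$, and $\|x*h\|_{s/2}\leq Z(D)\|h\|_{s/2}$. Partial summation gives $\|b\|_s^2\ll1/s$. Thus
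$$
 \|x*h\|_s^2\leq\|b\|_s^2+D^{-s}\|x*h\|_{s/2}^2\ll1/s\ll\|h\|_s^2 .
$$
Let $\gamma=1/1000$. Lemma \ref{orth} yields $\|x\|_s^2\ll Z(D)^\gamma$. For $d\leq D^\gamma$ we have $d^{2s}\leq Z(D)^{4\gamma}$. Summing over the embeddings, we get $Z(D^\gamma)\ll Z(D)^{5\gamma}$. So there is a constant $c>0$ such that, for all large $D$,
$$
 \log Z(D)\leq c+\tfrac1{200}\log Z(D^{1000}).
$$
Iterating $j$ times gives $\log Z(D)\leq2c+200^{-j}\log Z(D^{1000^j})$. By (\ref{rough}) the last term is $O(2^{-j}(\log D)^{2/3})$. Letting $j\to\infty$, we find $\log Z(D)\leq2c$.
\end{proof}

\section{Determination of the rational points}

We first combine the last three sections into one statement about arbitrary abelian varieties, and then derive the Main Theorem from it.

\begin{Proposition}\label{structure}
Let $A$ be an abelian variety over $K$ and let $B>0$. There are integers $\nu,r_0\geq1$ and a finite set $\Sigma$ of modular points $\Psi\in A(E_K)_0$ with $b_1(\Psi)\neq0$, such that each $\phi\in A(E_K)_0$ of logarithmic growth with constant $B$ satisfies
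\begin{equation}\label{sum}
 \nu\phi=\Psi_1(t^{d_1})+\dots+\Psi_r(t^{d_r})
\end{equation}
for some $0\leq r\leq r_0$, some $\Psi_i\in\Sigma$ and some positive integers $d_1<\dots<d_r$.
\end{Proposition}

\begin{proof}
Since $E_K=E\otimes K$ and $M_K=M\otimes K$, we may replace $A$ by its Weil restriction, which has the same Lie algebra and the same logarithms. So assume that $K=\Q$. Choose isogenies $u\colon A\to\prod_jA_j$ and $u'\colon\prod_jA_j\to A$, with $A_j$ simple, such that $u'u$ is multiplication by a positive integer $\nu_1$. We may assume that each factor of ${\rm GL}_2$-type is of the form $A_{f_j}$, with modular point $\psi_j$.

The components $\phi_j$ of $u(\phi)$ have logarithmic growth with constant $O(B)$. By Theorem \ref{gl2}, $\phi_j=0$ unless $A_j$ is of ${\rm GL}_2$-type. For the other $j$, Propositions \ref{expand} and \ref{finite} and the injectivity of $\log$ give
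$$
 \nu_2\phi_j=\sum_dm_{j,d}\,\psi_j(t^d).
$$
Here $\nu_2$ is independent of $\phi$ and $j$, the number of non-zero terms is bounded, and the $m_{j,d}\in\End_\Q(A_j)$ lie in a fixed finite set. Hence $\nu_1\nu_2\phi$ is the sum over $d$ of the points $u'((m_{j,d}\psi_j)_j)$, evaluated at $t^d$. Such a point has $b_1\neq0$ unless all $m_{j,d}$ vanish.
\end{proof}

We shall also use the Andr\'e--Oort theorem for products of modular curves, proved by Pila \cite[Theorem 1.1]{Pi}: a closed subvariety of $Y_1(N)_\C^r$ contains only finitely many maximal special subvarieties. Here a {\bf special subvariety} is, up to the order of the coordinates, a product of CM points and of curves parametrized by $\tau\mapsto(g_1\tau,\dots,g_k\tau)$ with $g_i\in{\rm GL}_2^+(\Q)$.

\begin{Theorem}\label{main}
Let $C$ be a curve of genus at least two over $K$. Then $C(E_K)=C(M_K)$, and all points of this set arise from finitely many of them by substitutions $t\mapsto t^n$.
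\end{Theorem}

\begin{proof}
By Faltings' theorem \cite{Fa}, $C(K)$ is finite. It therefore suffices to consider the non-constant $\phi\in C(E_K)$ with a given value $\phi(0)$. Use this value as the base point to embed $C$ into its Jacobian $J$, so that $\phi\in J(E_K)_0$.

\Part{A}{Growth}
Fix $\sigma\colon K\to\C$. A holomorphic differential $\omega$ on the compact surface $C^\sigma(\C)$ is bounded with respect to the hyperbolic metric. By the Schwarz--Pick lemma, $|\phi^*\omega/dt|\ll(1-|t|)^{-1}$ on $\D$, with a constant independent of $\phi$. Parseval's identity on the circle $|t|=1-1/(2X)$, for all $\sigma$ and a basis of differentials, gives $\sum_{n\leq X}|a_n|^2\ll X^2$. By partial summation, $\phi$ has logarithmic growth with a constant independent of $\phi$. So Proposition \ref{structure} applies, with the same $\nu$, $r_0$ and $\Sigma$ for all $\phi$.

\Part{B}{Modularity}
We recover the curve from its differentials, as in \cite[\S2.2]{BGGP}. Let $j\in M$ be the modular invariant. By (\ref{sum}) we have $\nu\phi\in J(M_K)$, so $\phi^*\omega=\nu^{-1}(\nu\phi)^*\omega$ lies in $M_K\,dj$ for every $\omega\in H^0(C,\Omega^1)$. Hence $\phi^*\colon K(C)\to E_K$ maps every ratio $x=\omega'/\omega$ of holomorphic differentials into $M_K$, and then also every function $dx/\omega$. These functions generate $K(C)$. Indeed, if $C$ is not hyperelliptic, the ratios alone do so. Otherwise they generate the fixed field of the hyperelliptic involution, which changes the sign of $dx/\omega$. Thus $\phi\in C(M_K)$.

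\Part{C}{Removing a common divisor}
Let $n$ be the greatest common divisor of the $d_i$ in (\ref{sum}). Then $\log\phi$ is a series in $t^n$, so the coordinates of $\phi$ have the form $x(t^n)$ with $x\in K((t))$. Write $x(t^n)y(t)=z(t)$ with $y,z\in\calO_K\T$ and $y\neq0$. Retaining only the exponents in a suitable residue class modulo $n$, we see that $x\in E_K$. Hence $\phi=\phi_0(t^n)$ with $\phi_0\in C(E_K)$, and $\phi_0$ satisfies (\ref{sum}) with the exponents $d_i/n$.

There are finitely many tuples $(\Psi_1,\dots,\Psi_r)$, and the right side of (\ref{sum}) determines $\phi$. It remains to show that for a fixed tuple only finitely many coprime $(d_1,\dots,d_r)$ occur.

\Part{D}{Finiteness}
Fix an embedding $K\subseteq\C$ and a level $N$ such that all $\Psi_i$ are morphisms $Y_1(N)\to J$. Let $C'$ be the image of $C$ under multiplication by $\nu$, and put
$$
 V=\{(y_1,\dots,y_r)\in Y_1(N)_\C^r:\Psi_1(y_1)+\dots+\Psi_r(y_r)\in C'\}.
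$$
By (\ref{sum}), the special curve $\Gamma$ parametrized by $\tau\mapsto(d_1\tau,\dots,d_r\tau)$ lies in $V$. We claim that it is a maximal special subvariety of $V$.

No coordinate is constant on $\Gamma$. A larger special subvariety would therefore be the product of the projections of $\Gamma$ to the blocks of a partition of $\{1,\dots,r\}$ into $k\geq2$ parts. For each block $I$ the point $\sum_{i\in I}\Psi_i(t^{d_i})$ is non-constant, because the $d_i$ are distinct and $b_1(\Psi_i)\neq0$. So $C'$ would contain a sum of $k$ irreducible one-dimensional subvarieties of $J$. Then $C'$ would equal the translate of the first of them by infinitely many different points, so its stabilizer would be infinite. As $0\in C'$, it would be an elliptic subgroup of $J$. But $C'$ generates $J$ and $\dim J\geq2$. This proves the claim.

By Pila's theorem only finitely many curves $\Gamma$ occur. The image of $\tau\mapsto(j(d_1\tau),j(d_i\tau))$ is the zero set of the modular polynomial of level $d_1d_i/\gcd(d_1,d_i)^2$, so $\Gamma$ determines these levels. This leaves finitely many possibilities for the ratios $d_i/d_1$, and hence for the coprime tuple $(d_1,\dots,d_r)$.
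\end{proof}

For example, let $C$ be the curve $y^2=x^5-x-1$. Its Jacobian $J$ has geometric endomorphism ring $\Z$, by \cite{Za}. If $J^m$ with $m\geq1$ were a geometric isotypic factor of some $A_f$, the field $F$ would embed into the $m\times m$ matrices over $\Q$, although $[F:\Q]=\dim A_f\geq2m$. So $C(E_K)=C(K)$ for every $K$. This set is finite and non-empty, which also shows that $E_K$ is not ample.

\begin{Corollary}\label{closed}
The field $M_K$ is algebraically closed in $E_K$.
\end{Corollary}

\begin{proof}
If $x\in E_K$ is algebraic over $M_K$, then $K(X_1(13))(x)\subseteq K((t))$ is the function field of a curve over $K$. Its genus is at least that of $X_1(13)$, which is two. By Theorem \ref{main} this field lies in $M_K$.
\end{proof}

\begin{Remark}\label{ubd}
Corollary \ref{closed} contains \cite[Theorem 1.0.1]{CDT}. Let $f$ be a modular form of integral weight $k$ for a subgroup of finite index in ${\rm SL}_2(\Z)$, holomorphic on the upper half plane and meromorphic at the cusps, whose expansion in $t=e^{2\pi i\tau/N}$ lies in $\Z[[t]]$. Let $\theta=\sum_{n\in\Z}t^{Nn^2}$, so that $\theta^2$ has weight one for $\Gamma_1(4)$. Then $f/\theta^{2k}$ lies in $E$. It is algebraic over $\C(j(t^N))$, hence over $\Q(j(t^N))$, because its coefficients are rational. So it lies in $M$, and $f$ is a form for a congruence subgroup.
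\end{Remark}

\begin{Theorem}\label{growth}
Let $A$ be an abelian variety over $K$. A point $\phi\in A(E_K)_0$ is modular if and only if it has logarithmic growth.
\end{Theorem}

\begin{proof}
If $\phi$ is modular, the invariant differentials pull back to cusp forms of weight two under each embedding of $K$. These are $O((1-|t|)^{-1})$ on $\D$, and we conclude as in Part A above. Conversely, if $\phi$ has logarithmic growth, then $\nu\phi\in A(M_K)$ by Proposition \ref{structure}. So the coordinates of $\phi$ are algebraic over $M_K$, and Corollary \ref{closed} applies.
\end{proof}

In higher dimension we replace the Schwarz lemma by the jet argument of Bloch, Ochiai and Green--Griffiths \cite{GG}, carried out on the disc.

\begin{Theorem}\label{sub}
Let $A$ be an abelian variety over $K$, let $\phi\in A(E_K)$, and let $V\subseteq A$ be its Zariski closure. Let $G$ be the identity component of the stabilizer of $V$. Then the image of $\phi$ in $A/G$ is modular, and so $\dim V\leq\dim G+1$. In particular, if a closed subvariety $V'$ of $A$ contains no translate of a non-zero abelian subvariety over $\bar K$, then $V'(E_K)=V'(M_K)$.
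\end{Theorem}

\begin{proof}
Dividing by $G$ and translating, we may assume that $V$ has finite stabilizer and that $0\neq\phi\in A(E_K)_0$. By Theorem \ref{growth} it suffices to prove logarithmic growth, and we may do this for one embedding $K\subseteq\C$ at a time. As $K((t))$ and $\C$ are linearly disjoint over $K$, the image of $\phi\colon\D\to A(\C)$ is Zariski dense in $V_\C$. Let $u=\log\phi\colon\D\to\C^g$, where $g=\dim A$, and put $\Theta(r)=\sum|b_n|^2r^{2n}$, with the Euclidean norm of $\C^g$.

\Part{A}{Jets}
Let $V_k\subseteq A_\C\times\C^{gk}$ be the Zariski closure of the image of $(\phi,u',\dots,u^{(k)})$. It is irreducible. Let $Z_k\subseteq V_\C$ be its fibre over $(u'(0),\dots,u^{(k)}(0))$. The $Z_k$ form a decreasing sequence of closed sets containing $0$.

Let $a\in\bigcap Z_k$, and let $P$ be a regular function near $a$ that vanishes on $V_\C$. By the chain rule, the $k$-th derivative of $P\circ\phi$ is $P_k(\phi,u',\dots,u^{(k)})$ for a regular function $P_k$, which vanishes on $V_k$. The $k$-th derivative of $P(\phi(t)+a)$ at $0$ is then $P_k(a,u'(0),\dots,u^{(k)}(0))=0$. So $\phi+a$ maps into $V_\C$, and $a$ stabilizes $V_\C$. It follows that $Z_k$ is finite for some $k$. The projection $V_k\to\C^{gk}$ is then generically finite onto its image. Hence the affine coordinates $x_i$ of $\phi$, in a projective embedding of $A$, are algebraic over the field generated by $\C$ and the components of $u',\dots,u^{(k)}$.

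\Part{B}{Characteristic functions}
Let $1/2\leq r<r'<1$, and let $T(r,\cdot)$ be the Nevanlinna characteristic. Up to a constant factor, $\Theta(r)$ is the Ahlfors--Shimizu characteristic of $\phi$ for a flat K\"ahler form on $A(\C)$. This form is bounded by a multiple of the Fubini--Study form, so $\Theta(r)\ll1+\sum_iT(r,x_i)$. If a meromorphic function $x$ is algebraic over $\C(y_1,\dots,y_m)$, then $T(r,x)\ll1+\sum T(r,y_i)$. Finally, for $1\leq l\leq k$ the Cauchy--Schwarz inequality gives $|u^{(l)}(t)|\ll\Theta(r')^{1/2}(r'-r)^{-k-1}$ on $|t|=r$. By Part A we obtain
$$
 \Theta(r)\leq c\log\big(2+\Theta(r')\big)+c\log\frac1{r'-r}\leq\frac12\,\Theta(r')+c'\log\frac1{r'-r},
$$
with $c$ and $c'$ independent of $r$ and $r'$. Apply this to consecutive terms of the sequence $r_i=r+\frac12(1-r)(1-2^{-i})$. The values $\Theta(r_i)$ are bounded, so
$$
 \Theta(r)\leq c'\sum_{i\geq0}2^{-i}\log\frac{2^{i+2}}{1-r}\ll\log\frac1{1-r}.
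$$
With $r=1-1/(2X)$ this is the required growth.

The bound on $\dim V$ follows because $M_K$ has transcendence degree one over $K$. If $\phi\in V'(E_K)$, then $G=0$, which gives the last assertion.
\end{proof}

These results realize no new Galois group over $\Q$, and they say nothing about curves over $K(t)$ that are not defined over $K$. They do show how close $E_K$ is to $K(t)$ for the curves that we have considered:

\begin{Corollary}
Let $C$ be a curve of genus at least two over a number field $K$. Then $C(E_K)=C(K(t))$ if and only if no modular curve $X_1(N)$ admits a non-constant $K$-morphism to $C$.
\end{Corollary}

\begin{proof}
We have $C(K(t))=C(K)$, and $C(E_K)=C(M_K)$ by Theorem \ref{main}. The points of $C(M_K)$ outside $C(K)$ are those defined by non-constant morphisms $X_1(N)\to C$.
\end{proof}

\begin{thebibliography}{BGGP05}

\bibitem[ABS15]{ABS} C.~Aistleitner, I.~Berkes and K.~Seip. GCD sums from Poisson integrals and systems of dilated functions. {\em J. Eur. Math. Soc.} 17, 2015.

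\bibitem[ASD71]{ASD} A.~O.~L.~Atkin and H.~P.~F.~Swinnerton-Dyer. Modular forms on noncongruence subgroups. {\em Proc. Sympos. Pure Math.} 19, 1971.

\bibitem[BGGP05]{BGGP} M.~Baker, E.~Gonz\'alez-Jim\'enez, J.~Gonz\'alez and B.~Poonen. Finiteness results for modular curves of genus at least 2. {\em Amer. J. Math.} 127, 2005.

\bibitem[Bos01]{Bo} J.-B.~Bost. Algebraic leaves of algebraic foliations over number fields. {\em Publ. Math. IH\'ES} 93, 2001.

\bibitem[Car86]{Ca} H.~Carayol. Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert. {\em Ann. Sci. \'Ecole Norm. Sup.} 19, 1986.

\bibitem[CC85]{CC} D.~V.~Chudnovsky and G.~V.~Chudnovsky. Pad\'e approximations and Diophantine geometry. {\em Proc. Nat. Acad. Sci. USA} 82, 1985.

\bibitem[CDT25]{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang. The unbounded denominators conjecture. {\em J. Amer. Math. Soc.} 38, 2025.

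\bibitem[Fal83]{Fa} G.~Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. {\em Invent. Math.} 73, 1983.

\bibitem[FP11]{FP11} A.~Fehm and E.~Paran. Galois theory over rings of arithmetic power series. {\em Adv. Math.} 226, 2011.

\bibitem[FP14]{FP14} A.~Fehm and E.~Paran. Split embedding problems over the open arithmetic disc. {\em Trans. Amer. Math. Soc.} 366, 2014.

\bibitem[GG80]{GG} M.~Green and P.~Griffiths. Two applications of algebraic geometry to entire holomorphic mappings. In {\em The Chern Symposium 1979}. Springer, 1980.

\bibitem[Gra01]{Gra} P.~Graftieaux. Formal subgroups of abelian varieties. {\em Invent. Math.} 145, 2001.

\bibitem[Gro90]{Gro} B.~Gross. A tameness criterion for Galois representations associated to modular forms (mod $p$). {\em Duke Math. J.} 61, 1990.

\bibitem[Har88]{Ha} D.~Harbater. Galois covers of an arithmetic surface. {\em Amer. J. Math.} 110, 1988.

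\bibitem[Her12]{He} M.~Herblot. Algebraic points on meromorphic curves. Preprint, 2012.

\bibitem[Hon68]{Ho} T.~Honda. Formal groups and zeta-functions. {\em Osaka J. Math.} 5, 1968.

\bibitem[Kat72]{Ka} N.~Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). {\em Invent. Math.} 18, 1972.

\bibitem[KW09]{KW} C.~Khare and J.-P.~Wintenberger. Serre's modularity conjecture (I), (II). {\em Invent. Math.} 178, 2009.

\bibitem[LL12]{LL} W.-C.~W.~Li and L.~Long. Fourier coefficients of noncongruence cuspforms. {\em Bull. London Math. Soc.} 44, 2012.

\bibitem[Phi86]{Ph} P.~Philippon. Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs. {\em Bull. Soc. Math. France} 114, 1986.

\bibitem[Pil11]{Pi} J.~Pila. O-minimality and the Andr\'e--Oort conjecture for $\C^n$. {\em Ann. of Math.} 173, 2011.

\bibitem[Poi10]{Poi} J.~Poineau. Raccord sur les espaces de Berkovich. {\em Algebra Number Theory} 4, 2010.

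\bibitem[Pop86]{Pop} D.~Popescu. General N\'eron desingularization and approximation. {\em Nagoya Math. J.} 104, 1986.

\bibitem[Ran39]{Ra} R.~A.~Rankin. Contributions to the theory of Ramanujan's function $\tau(n)$ and similar arithmetical functions II. {\em Proc. Cambridge Philos. Soc.} 35, 1939.

\bibitem[Rib04]{Ri} K.~Ribet. Abelian varieties over $\Q$ and modular forms. In {\em Modular curves and abelian varieties}, Progr. Math. 224. Birkh\"auser, 2004.

\bibitem[Shi71]{Sh} G.~Shimura. {\em Introduction to the arithmetic theory of automorphic functions}. Princeton University Press, 1971.

\bibitem[ST68]{ST} J.-P.~Serre and J.~Tate. Good reduction of abelian varieties. {\em Ann. of Math.} 88, 1968.

\bibitem[Zar00]{Za} Yu.~G.~Zarhin. Hyperelliptic Jacobians without complex multiplication. {\em Math. Res. Lett.} 7, 2000.

\end{thebibliography}

\end{document}
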